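\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Cs}{C_{\mathrm{std}}}
\newcommand{\Cf}{C_{\mathrm{fix}}}
\newcommand{\Ca}{C_{\mathrm{ad}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eop}{\hfill$\Box$\vspace{0.1in}}

\begin{document}

\title{\large\bf The necessity of zero-error codes for interactive communication\\ at the Shannon capacity of a noisy channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties who take turns sending messages can hold their conversation over a noisy channel at a positive rate. Whether this rate can reach the Shannon capacity $C$ has been open at general noise levels, even for the binary symmetric channel. We answer the question for every discrete memoryless channel with $C>0$. For one-bit messages and a fixed speaking order, the interactive capacity equals $C$ if and only if $C=1$ and the channel carries a noiseless bit. With noiseless feedback and an adaptive speaking order, equality holds if and only if a single message can be sent at capacity, with zero error, by a variable-length code.

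The converses adapt the reduction by which Sahai and Mitter turned stabilizing controllers into feedback codes. They give an explicit gap, which stays above a fixed fraction of $C$ as a binary symmetric channel becomes very noisy. Finally, for $k$-bit messages with feedback and an adaptive order, the interactive capacity is shown to be $C-(C^2/D+o(1))(\log k)/k$, where $D$ is the largest divergence between two rows of the channel.
\end{abstract}

\section{Introduction}

The capacity $C$ of a noisy channel is approached by collecting many bits and protecting them together. A conversation offers no such opportunity. Each message responds to the one before it, so the speaker has only a short message in hand, and an unnoticed error makes the rest of the exchange irrelevant. Schulman showed that any conversation can nevertheless be simulated reliably at a positive rate \cite{Schulman92,Schulman96}. The best such rate is the interactive capacity. It cannot exceed $C$, and the first thing one would like to know is whether it is any smaller.

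Kol and Raz gave the first separation \cite{KolRaz}. For the binary symmetric channel (BSC) with crossover probability $\epsilon\to0$, they proved the upper bound $1-\Omega(\sqrt{h(\epsilon)})$, where $h$ is the binary entropy function. Their bound uses messages whose length is tuned to $\epsilon$, and it assumes a fixed speaking order and no feedback. Haeupler showed that it does not extend to conversations with one-bit messages, for which the rate $1-O(\sqrt\epsilon)$ is achievable \cite{Haeupler}. The rate $1-O(h(\epsilon))$ is achievable with feedback \cite{GellesHaeupler} or with long messages \cite{HV}. Efremenko, Kol, Paramonov and Saxena found another source of loss, in irregular speaking orders over large alphabets \cite{EKPS}.

These results do not decide the question for a channel such as the BSC with $\epsilon=0.11$. Ben-Yishai, Kim, Ordentlich and Shayevitz proved that a fraction $0.0302$ of capacity is achievable on every binary memoryless symmetric channel \cite{BKOS}; see \cite{AM} for further lower bounds. They asked for a nontrivial upper bound for a fixed channel, noting that none was known even for the BSC.\footnote{Their model also lets the conversation itself choose who speaks next, which lowers the trivial bound to $C/2$. We treat alternating conversations, for which the trivial bound is $C$.} The answer is not obvious, since rich families of finite-state conversations can be simulated at rate $C$ \cite{FiniteState}.

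Sahai and Mitter met a similar question in control \cite{SM}. They ran a stabilizing observer and controller, as black boxes, on a simulated plant and hid a message in the plant's disturbance. This produces a code for the channel with noiseless feedback, whether or not the control system had such feedback. The code is reliable because lingering errors are costly inside the loop. Limits on reliability thereby become limits on control.

We apply this idea to conversations, with the parties' private inputs in place of the disturbance. As in \cite{KolRaz}, the inputs label a tree at random, and information about the unused branches is wasted. There are no unstable dynamics to punish uncertainty, and the main new step is an inequality that does this job. It charges $1/\gamma$ bits of capacity for each bit of information about a message, where $\gamma$ is the current posterior confidence in the other party's earlier messages. Near capacity, each message must therefore be known almost surely before the reply begins, and no time is left to pay for that certainty.

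Section~\ref{sec:setup} defines the problem. Section~\ref{sec:nec} extracts a reliable code for a single message from any simulation with rate near $C$, and deduces an explicit gap for channels with no zero transition probabilities. Section~\ref{sec:suf} gives the reverse reduction and characterizes equality under feedback and an adaptive order. Section~\ref{sec:fixed} treats fixed orders, and shows that with one-bit messages only a noiseless bit can be used at capacity. Section~\ref{sec:long} finds the exact leading term of the gap for long messages with feedback. Section~\ref{sec:disc} discusses what remains open.

\section{Problem definition and basic challenges}\label{sec:setup}

Section~\ref{sec:sim} defines interactive capacity under three information patterns. Section~\ref{sec:single} recalls the one-way codes to which the problem will be reduced, and Section~\ref{sec:why} explains why a reduction is needed.

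Throughout, $Q(y|x)$ is a memoryless channel with finite alphabets and capacity $C>0$, and it is used in both directions. Logarithms are to base 2, and $a\wedge b=\min(a,b)$. Put
\[
D=\max_{x,x'}D_{\rm KL}\big(Q(\cdot|x)\,\|\,Q(\cdot|x')\big).
\]
Then $C\le D\le\infty$. Outputs that never occur are discarded, so $D<\infty$ exactly when every entry of $Q$ is positive.

\subsection{The simulation problem}\label{sec:sim}

Fix an integer $M\ge2$ and let $k=\log M$. A \emph{node} is a string over $\{1,\dots,M\}$ of length at most $n$. It is \emph{internal} if its length is less than $n$. Alice owns the internal nodes of even length, and Bob owns those of odd length.

\begin{definition}
A \emph{conversation} assigns a label $\xi(v)\in\{1,\dots,M\}$ to every internal node $v$. Alice knows the labels $A$ of her nodes and Bob knows the labels $B$ of his. The \emph{transcript} $P=P_1\cdots P_n$ is given by $P_j=\xi(P^{j-1})$, where $P^{j-1}=P_1\cdots P_{j-1}$. The \emph{author} of message $j$ is Alice for odd $j$ and Bob for even $j$.
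\end{definition}

A \emph{simulation} has $N$ time slots. In slot $t$ one party, the speaker, chooses an input $X_t$ from its labels and its observations, and the channel produces $Y_t$. At the end, both parties guess $P$. The error probability is the maximum, over conversations, of the probability that either guess is wrong. All rules may depend on unlimited shared randomness. We consider three information patterns.
\begin{enumerate}
\item \emph{Standard.} The speaker of each slot is fixed in advance. Each party sees only the outputs of the other party's slots.
\item \emph{Fixed order with feedback.} The speaker of each slot is fixed in advance. Both parties see every output.
\item \emph{Adaptive order with feedback.} Both parties see every output, and the speaker of slot $t$ is a function of $Y^{t-1}$.
\end{enumerate}

\begin{definition}
A rate $R>0$ is \emph{achievable} if there are simulations with $n\to\infty$, $nk/N\to R$ and error probability tending to zero. The \emph{interactive capacities} $\Cs(M)$, $\Cf(M)$ and $\Ca(M)$ are the suprema of the achievable rates under the three patterns.
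\end{definition}

Each pattern includes the preceding one, so
\[
\Cs(M)\le\Cf(M)\le\Ca(M)\le C.
\]
The last inequality is the usual converse, and is recovered in (\ref{eq:W}) below.

\subsection{Codes for a single message}\label{sec:single}

\begin{definition}
An \emph{$(M,T,p)$ code} sends one message, uniform on $M$ values, over $Q$ with noiseless feedback. The decoder decides from the outputs when to stop. The mean number of channel uses is at most $T$ and the error probability is at most $p$. Shared and private randomness are allowed.
\end{definition}

Fixing the randomness shows that such a code is a mixture of deterministic codes. Fano's inequality gives \cite{PPV}
\begin{equation}\label{eq:fano}
(1-p)k-h(p)\le CT\qquad (p\le 1/2).
\end{equation}

\begin{example}\label{ex:bec}
On a binary erasure channel with erasure probability $\epsilon\in(0,1)$, repeat a bit until it arrives. This is a $(2,1/C,0)$ code, since $C=1-\epsilon$. If the parties change turns at each arrival, they converse at rate $C$. Thus $\Ca(2)=C$ can hold on a noisy channel.
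\end{example}

\subsection{Why a reduction is needed}\label{sec:why}

On a BSC, one bit cannot be made very reliable in $1/C$ uses. This alone proves nothing, because a simulation need not finish one message before starting the next. Bob may answer the likelier version of Alice's message, answer both versions, or send the sum of his two answers. Errors may be repaired much later, and one channel input may depend on many messages. A converse has to cover all such strategies.

\section{Single-message codes and their necessity}\label{sec:nec}

The following theorem says that these strategies are of little help near capacity.

\begin{theorem}\label{thm:nec}
Suppose that $R$ is achievable with feedback and an adaptive order, and put $w=k(C/R-1)$. For every $\eta\in(0,1/4]$ and $\zeta>0$, there is an $(M,\,k/R+\zeta,\,p)$ code with
\[
p=\eta+\sqrt{w/\eta}+12w/\eta+\zeta .
\]
\end{theorem}

The proof occupies Sections~\ref{sec:track}--\ref{sec:build}, and Section~\ref{sec:impl} draws its first consequences.

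\subsection{Tracking the messages}\label{sec:track}

Take a simulation with error probability $p_n$ from a sequence that achieves $R$. Make all labels independent and uniform. Fix the shared randomness so that the error probability, now averaged over the labels, is at most $p_n$.

The probability of an output history $y$ given the labels is a product of a function of $(A,y)$ and a function of $(B,y)$. This gives the familiar rectangle property:
\begin{itemize}
\item[(R)] Given $Y^{t}=y$, the labels $A$ and $B$ are independent. Moreover, the pair consisting of $Y_{t+1}$ and its speaker's labels is independent of the other party's labels. Both facts survive further conditioning on an event about $A$ and an event about $B$.
\end{itemize}
We condition only on events of positive probability.

By (R), the two final guesses are independent given $Y^N$. The conditional probability that they agree is therefore at most that of the likeliest value of Alice's guess. This value is a function of $Y^N$. It equals her guess with probability at least $1-p_n$, and so it equals $P$ with probability at least $1-2p_n$. Define
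\begin{equation}\label{eq:W}
\Lambda=H(P|Y^N),\qquad W=NC-I(P;Y^N)=NC-nk+\Lambda\ge0 .
\end{equation}
Fano's inequality gives $\Lambda\le1+2p_nnk$. Hence $\Lambda/n\to0$ and $W/n\to w$. The quantity $W$ is the capacity that the simulation wastes.

For each message $j$, consider an observer who knows the earlier messages and the outputs. Let $\G_{j,t}$ be the $\sigma$-field generated by $(P^{j-1},Y^t)$, and put
\[
\theta_{j,t}(c)=\Pr(P_j=c\,|\,\G_{j,t}),\qquad d_{j,t}=k-H(\theta_{j,t}).
\]
Let $a_{j,t}$ be the value of $I(P_j;Y_t\,|\,P^{j-1}=v,\,Y^{t-1}=y)$ at the realized $(v,y)$. By (R), it is zero unless the author of $j$ speaks in slot $t$. The process $d_{j,t}$ is a nonnegative submartingale that starts at $0$ and has conditional mean increments $a_{j,t}$. So for any stopping time $\sigma\le N$ of $(\G_{j,t})_t$,
\begin{equation}\label{eq:stop}
E[d_{j,\sigma}]=E\sum_{t\le\sigma}a_{j,t}.
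\end{equation}
The chain rule gives $E\sum_{j,t}a_{j,t}=I(P;Y^N)$ and $\sum_jE[H(\theta_{j,N})]=\Lambda$.

For a node $v$, let $\A_v$ be the event that Alice's labels at her proper prefixes of $v$ all point toward $v$. Define $\B_v$ in the same way for Bob. The event that $v$ is a prefix of $P$, written $v\preceq P$, is $\A_v\cap\B_v$. Put
\begin{equation}\label{eq:gamma}
\gamma_{j,t}=\prod_{i<j,\ j-i\ {\rm odd}}\theta_{i,t}(P_i).
\end{equation}
If Bob owns $u$, then (R) gives
\[
\Pr(\xi(u)=c\,|\,u\preceq P,Y^t)=\frac{\Pr(\B_{uc}|Y^t)}{\Pr(\B_u|Y^t)}.
\]
The product (\ref{eq:gamma}) therefore telescopes. When $P^{j-1}=v$, it equals $\Pr(\B_v|Y^t)$ if Alice is the author of $j$, and $\Pr(\A_v|Y^t)$ if Bob is. It measures the confidence in what the \emph{other} party has said before message $j$.

\subsection{The price of speaking early}

\begin{lemma}\label{lem:price}
Every simulation satisfies
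\begin{equation}\label{eq:price}
E\sum_{j=1}^n\sum_{t=1}^N\frac{a_{j,t}}{\gamma_{j,t-1}}\le NC .
\end{equation}
Consequently, for every $b\in(0,1)$,
\begin{equation}\label{eq:spec}
E\sum_{j,t}a_{j,t}\,1\{\gamma_{j,t-1}\le b\}\le\frac{b}{1-b}\,W .
\end{equation}
\end{lemma}

\emph{Proof:} List Alice's nodes in order of length, and expand $I(A;Y^N)$ by the chain rule. The label $\xi(v)$ is independent of the earlier labels, and these determine whether $\A_v$ occurs. The term belonging to $v$ is therefore at least $k-H(\xi(v)\,|\,Y^N,1_{\A_v})$, which is at least
\[
\Pr(\A_v)\,I(\xi(v);Y^N|\A_v)
=\sum_{t,y}\Pr(\A_v,Y^{t-1}=y)\,I(\xi(v);Y_t\,|\,\A_v,Y^{t-1}=y).
\]
Keep only the terms with $\Pr(v\preceq P,Y^{t-1}=y)>0$. In such a term, conditioning on $\B_v$ as well leaves the mutual information unchanged. Indeed, if Alice speaks then $(A,Y_t)$ is independent of $B$, and if Bob speaks then both informations are zero. Property (R) also gives
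\[
\Pr(\A_v,Y^{t-1}=y)=\frac{\Pr(v\preceq P,Y^{t-1}=y)}{\Pr(\B_v|Y^{t-1}=y)} .
\]
Summing over Alice's nodes yields
\[
I(A;Y^N)\ge E\sum_{j\ {\rm odd}}\sum_t \frac{a_{j,t}}{\gamma_{j,t-1}} .
\]
The same holds for Bob and even $j$. Since $A$ and $B$ are independent,
\[
I(A;Y^N)+I(B;Y^N)\le I(A,B;Y^N)\le NC,
\]
which proves (\ref{eq:price}). Subtracting $I(P;Y^N)$ gives $E\sum a_{j,t}(1/\gamma_{j,t-1}-1)\le W$. All terms in this sum are nonnegative, so (\ref{eq:spec}) follows.\eop

\subsection{Giving each message its own time}

Fix $\eta\in(0,1/4]$. Let $\tau_j$ be the first time $t\le N$ at which $\max_c\theta_{j,t}(c)>1-\eta$, with $\tau_j=\infty$ if there is none. Put $\sigma_1=0$ and
\[
\sigma_j=\max\{\tau_i:\ i<j,\ j-i\ {\rm odd}\}.
\]
Both $\tau_j$ and $\sigma_j$ are stopping times of $(\G_{j,t})_t$.

Call $j$ \emph{early} if $\tau_j\le\sigma_j\wedge N$; the index $0$ is never early. Call $j$ \emph{bad} if $j$ is early, $j-1$ is early, or $\tau_j=\infty$. The \emph{window} of $j$ is empty if $j-1$ is early. Otherwise it is the set of slots $t$ with $\sigma_j<t\le\tau_j\wedge N$. The observer of message $j$ knows by time $\sigma_j\wedge N$ whether this window is empty.

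\begin{lemma}\label{lem:win}
Let $S=(1-\eta)W/\eta$.
\begin{itemize}
\item[a.] $\sum_jE[d_{j,\sigma_j\wedge N}]\le S$.
\item[b.] $\sum_j\Pr(j\text{ early})\le S/(1-h(\eta))$ and $\sum_j\Pr(\tau_j=\infty)\le\Lambda/\eta$. Hence $\sum_j\Pr(j\text{ bad})\le12S+\Lambda/\eta$.
\item[c.] The windows are disjoint. If $j$ is not bad, then $\sigma_j=\max_{i<j}\tau_i$ and its window is the nonempty interval $(\sigma_j,\tau_j]$.
\end{itemize}
\end{lemma}

\emph{Proof of [a]:} If $t\le\sigma_j\wedge N$, then $\tau_i>t-1$ for some $i<j$ with $j-i$ odd. One factor of $\gamma_{j,t-1}$ is then at most $1-\eta$. Apply (\ref{eq:stop}) and (\ref{eq:spec}).

\emph{Proof of [b]:} The quantity $d_{j,t}$ is the divergence of $\theta_{j,t}$ from the uniform law. At time $\tau_j$, some value of prior probability at most $1/2$ has posterior probability above $1-\eta$. Data processing gives $d_{j,\tau_j}\ge1-h(\eta)$. Let $F_j$ be the event that the window of $j$ is nonempty. It is disjoint from the event that $j$ is early, so optional stopping gives
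\begin{equation}\label{eq:early}
E[d_{j,\sigma_j\wedge N}]\ge E[d_{j,\sigma_j\wedge\tau_j\wedge N}]\ge(1-h(\eta))\Pr(j\text{ early})+E[d_{j,\sigma_j}1_{F_j}].
\end{equation}
Together with [a], this proves the first bound. If $\tau_j=\infty$, then $H(\theta_{j,N})\ge-\log(1-\eta)\ge\eta$, which proves the second. The third follows because $1-h(1/4)>1/6$.

\emph{Proof of [c]:} Suppose that the window of $j\ge2$ is nonempty. Then $\tau_{j-1}\le\sigma_j<N$ and $j-1$ is not early. Hence $\sigma_{j-1}<\tau_{j-1}\le\sigma_j$, and so $\sigma_j=\max_{i<j}\tau_i$. The window thus begins after all earlier windows have ended. If $j$ is not bad, the definitions give $\sigma_j<\tau_j\le N$, and its window is $(\sigma_j,\tau_j]$.\eop

\subsection{Building the code}\label{sec:build}

\emph{Proof of Theorem~\ref{thm:nec}:} The encoder and decoder use shared randomness to draw an index $J$ uniformly from $\{1,\dots,n\}$. They then draw $(v,y)=(P^{J-1},Y^{\sigma_J\wedge N})$ from its law in the simulation. No real channel use has occurred so far. If the window of $J$ is empty, they stop and the decoder guesses arbitrarily.

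Otherwise, suppose that Alice owns $v$; the other case is symmetric. The encoder couples its uniform message $m$ to a value $m'$ with law $\theta_{J,\sigma_J}$, so that $\Pr(m'\ne m)$ is the total variation distance between the two laws. It privately draws Alice's labels given $\A_v$, $y$ and $\xi(v)=m'$. Bob's labels are drawn from the shared randomness, given $\B_v$ and $y$. By (R), all the labels together have their original conditional law.

The simulation now resumes. Alice's slots use the real channel. Bob's slots, including their noise, are simulated at both ends from the shared randomness. Thanks to feedback, both ends know the entire history. At the end of the window, the decoder stops and outputs the likeliest value under $\theta_{J,t}$.

The windows are disjoint, so the mean length is at most $N/n$. When $J$ is not bad, the decoder stops at $\tau_J$, and its output differs from $m'$ with conditional probability less than $\eta$. Pinsker's inequality, Jensen's inequality and Lemma~\ref{lem:win}[a] give $\Pr(m'\ne m)\le\sqrt{S/n}$. The error probability is therefore at most
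\begin{equation}\label{eq:err}
\eta+\sqrt{\frac Sn}+\frac{12S}{n}+\frac{\Lambda}{n\eta}.
\end{equation}
Since $S\le W/\eta$, taking $n$ large proves the theorem.\eop

\subsection{Implications}\label{sec:impl}

\subsubsection{Zero error at capacity}

\begin{corollary}\label{cor:zero}
If $\Ca(M)=C$, then there is a deterministic $(M,k/C,0)$ code.
\end{corollary}

\emph{Proof:} Choose $\eta$ small and then $R$ close to $C$. Theorem~\ref{thm:nec} gives an $(M,\,k/C+1/i,\,1/i^2)$ code for each positive integer $i$. One of its deterministic components has mean length $T_i$ and error probability $p_i$ with $T_i+ip_i\le k/C+2/i$.

A deterministic code attaches one of finitely many instructions to each finite output string. The instruction either stops and names a message, or lists the next input for each message. Pass to a subsequence along which every instruction is eventually constant, and consider the limit code.

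The mean length is the sum over $t\ge0$ of the probability of not having stopped by time $t$. The error probability is the sum over $t$ of the probability of stopping wrongly at time $t$. Each of these terms depends on finitely many instructions. By Fatou's lemma, the limit code has mean length at most $k/C$ and error probability zero.\eop

\subsubsection{An explicit gap}

When all entries of $Q$ are positive, no output ever rules out a message, so the corollary gives $\Ca(M)<C$ for every $M$. For one-bit messages, the gap can be quantified by bounding how fast log-odds grow, as in Burnashev's converse \cite{Burnashev}. Put
\[
\Psi(x)=(1-2x)\log\frac{1-x}{x}.
\]

\begin{theorem}\label{thm:gap}
Suppose that $L=D/C$ is finite. If $\eta\in(0,1/4]$ and $\Psi(\eta)>L$, then $\Ca(2)\le C/(1+w_0)$, where
\[
w_0=\big(\Psi(\eta)-L\big)\left(L+\frac{2(1-\eta)\Psi(\eta)}{\eta\,(1-h(\eta))}\right)^{-1}>0 .
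\]
In particular, $\Ca(2)\le0.999\,C$ for every BSC with $0.1\le\epsilon<1/2$.
\end{theorem}

\emph{Proof:} With $u=1-2x$,
\[
\Psi(x)\ln2=\sum_{i\ge1}\frac{2u^{2i}}{2i-1},\qquad
(1-h(x))\ln2=\sum_{i\ge1}\frac{u^{2i}}{2i(2i-1)} .
\]
The ratio of the $i$-th coefficients is $4i$, which increases with $i$. Hence $\Psi(x)/(1-h(x))$ increases with $|1-2x|$.

Given $\G_{j,t-1}$ and either value of $P_j$, the law of $Y_t$ is a mixture of rows of $Q$. The mean increment of the posterior log-odds of the true value of $P_j$ is a divergence between two such mixtures. By convexity it is at most $D$. The conditional mean of these log-odds given $\G_{j,t}$ is $\Psi(\theta_{j,t}(1))$. Thus $\Psi(\theta_{j,t}(1))-Dt$ is a supermartingale.

At the start of a nonempty window, $\theta_{j,\sigma_j}(1)$ lies in $[\eta,1-\eta]$. The value of $\Psi$ there is at most $\Psi(\eta)d_{j,\sigma_j}/(1-h(\eta))$. At the end of the window it is nonnegative, and it exceeds $\Psi(\eta)$ if $j$ is not bad. Optional stopping gives
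\[
D\,E[\text{length of the window of }j]\ge\Psi(\eta)\left(1-\Pr(j\text{ bad})-\frac{E[d_{j,\sigma_j}1_{F_j}]}{1-h(\eta)}\right).
\]
Sum over $j$, and use (\ref{eq:early}) and Lemma~\ref{lem:win}:
\[
DN\ge\Psi(\eta)\left(n-\frac{2S}{1-h(\eta)}-\frac\Lambda\eta\right).
\]
Since $N/n\to(1+w)/C$ and $S/n\to(1-\eta)w/\eta$, this rearranges to $w\ge w_0$.

For the BSC, $L=\Psi(\epsilon)/(1-h(\epsilon))$. This decreases with $\epsilon$ and is below $4.78$ at $\epsilon=0.1$. With $\eta=1/64$ we have $5.79<\Psi(\eta)<5.80$ and $1-h(\eta)>0.883$, so $w_0>0.0012$.\eop

\section{The sufficiency of single-message codes}\label{sec:suf}

In the other direction, the code is the black box. Feedback tells a speaker when a message has been decoded wrongly, and one extra symbol lets the speaker retract it. Backspace symbols of this kind are standard in interactive coding with feedback \cite{EGH}.

\begin{theorem}\label{thm:suf}
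An $(M+1,T,p)$ code with $p<1/6$ gives $\Ca(M)\ge(1-6p)k/T$. An $(M,T,0)$ code gives $\Ca(M)\ge k/T$.
\end{theorem}

\emph{Proof:} Extend the conversation beyond depth $n$ with constant labels. The parties keep a common string $s$, initially empty. A party \emph{objects} to $s$ if one of its own symbols in $s$ differs from its label at the corresponding node.

In each round, the owner of $s$ uses the code once. It sends a backspace if it objects, and sends $\xi(s)$ otherwise. A decoded label is appended to $s$. A decoded backspace deletes the last two symbols, or does nothing if there are fewer than two. The code's messages are permuted at random in each round. This makes the pairs (duration, error indicator) independent and identically distributed, whatever the conversation.

Let $g$ be the length of the longest common prefix of $s$ and the transcript, and let $e=|s|-g$. Let $u=1$ if $e>0$ and the owner of $s$ does not object, and let $u=0$ otherwise. A correctly decoded round increases
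\[
\Phi=g-2e-3u
\]
by at least 1. There are three cases.
\begin{itemize}
\item If $e=0$, then $g$ increases by 1.
\item If $u=1$, then $e$ increases by 1. The turn passes to the author of the first wrong symbol, who objects, so $u$ becomes 0.
\item If the owner objects, then $e\ge2$, since the last symbol belongs to the other party. So $e$ decreases by 2, while $u$ increases by at most 1.
\end{itemize}
No round decreases $\Phi$ by more than 5. After $r$ rounds with $f$ errors, we therefore have $g\ge r-6f$. By the law of large numbers, $g\ge(1-6p-o(1))N/T$ after $N$ slots, with probability tending to 1. Both parties output the first $n$ symbols of $s$. If $p=0$, the backspace is never needed.\eop

Corollary~\ref{cor:zero} and Theorem~\ref{thm:suf} together give an exact criterion.

\begin{theorem}\label{thm:adaptive}
$\Ca(M)=C$ if and only if the channel has an $(M,\,k/C,\,0)$ code.
\end{theorem}

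For a binary-input channel and $M=2$, the criterion is easy to evaluate. In a deterministic $(2,1/C,0)$ code, every channel use must convey exactly $C$ bits about the message. The capacity-achieving input law is unique, and the first use shows that it is uniform. After one output, the posterior must then be either degenerate or uniform. Every output is thus either decisive or uninformative, and the channel is an erasure channel, possibly a noiseless one.

\section{Fixing the speaking order}\label{sec:fixed}

The scheme of Example~\ref{ex:bec} changes speakers at random times. A fixed order cannot follow it, and the same reduction turns this observation into a stronger necessary condition.

\begin{theorem}\label{thm:fixed}
$\Cf(M)=C$ if and only if the channel has a zero-error feedback code for $M$ messages whose length is fixed and at most $k/C$.
\end{theorem}

\emph{Proof:} Given such a code, the parties use it in turn.

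Conversely, suppose that $\Cf(M)=C$. Choose fixed-order simulations with $n\to\infty$, $N/n\to k/C$, $W/n\to0$ and $\Lambda/n\to0$. Let $\eta\to0$ slowly enough that $(W+\Lambda)/(n\eta)\to0$. Then the error bound (\ref{eq:err}) tends to zero, and so does $\Pr(J\text{ bad})$.

Let $U_j$ count the slots in the window of $j$ that belong to its author, and let $U'_j$ count the other slots in that window. The code of Section~\ref{sec:build} uses the real channel $U_J$ times, so (\ref{eq:fano}) gives $E[U_J]\ge k/C-o(1)$. Disjointness gives $E[U_J+U'_J]\le N/n$. Hence
\begin{equation}\label{eq:U}
E[U_J]\to k/C,\qquad E[U'_J]\to0 .
\end{equation}

Let $\ell_j$ be the number of consecutive slots, starting with slot $\sigma_j+1$, that the fixed order assigns to the author of $j$. Set $\ell_j=0$ if the window is empty. Suppose that $j<n$, that neither $j$ nor $j+1$ is bad, and that $U'_j=U'_{j+1}=0$. By Lemma~\ref{lem:win}[c], $\sigma_{j+1}=\tau_j$. All slots in $(\sigma_j,\tau_j]$ then belong to the author of $j$, and slot $\tau_j+1$ belongs to the other party. So $U_j=\ell_j$, and it follows that $\Pr(U_J\ne\ell_J)\to0$.

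The number $\ell_J$ is determined by the shared randomness before any real transmission. Truncate or pad the code to exactly $\ell_J$ uses. This gives a mixture of deterministic fixed-length codes whose overall error probability still tends to zero.

Put $\ell^*=\lfloor k/C\rfloor$. By (\ref{eq:U}) and Markov's inequality,
\[
\liminf\Pr(\ell_J\le\ell^*)\ge1-\frac{k/C}{\ell^*+1}>0 .
\]
There are finitely many deterministic codes of length at most $\ell^*$. If all of them had positive error probability, the error of the mixture could not tend to zero.\eop

This answers the question of the introduction in its original setting.

\begin{corollary}\label{cor:main}
$\Cs(2)=C$ if and only if $C=1$ and two channel inputs have no possible output in common. Moreover, if the feedback zero-error capacity \cite{Shannon} is less than $C$, then $\Cs(M)\le\Cf(M)<C$ for every $M$.
\end{corollary}

\emph{Proof:} If $\Cf(M)=C$, repeating the code of Theorem~\ref{thm:fixed} gives zero-error communication with feedback at rate $C$. This proves the second statement.

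If $\Cs(2)=C$, the theorem gives a zero-error code for two messages with fixed length $1\le\ell\le1/C$. Hence $C\le1$. If every two inputs shared an output, one could build, slot by slot, an output string that is possible under both messages. So two inputs share no output, and this implies $C\ge1$. Conversely, two such inputs carry the conversation at rate 1 without feedback.\eop

In particular, $\Cs(M)<C$ for every BSC with $0<\epsilon<1/2$, every binary erasure channel with $0<\epsilon<1$, and every $M$.

\section{Long messages}\label{sec:long}

\subsection{Overview}

Long messages leave more room for coding, so the gap should shrink as $k$ grows. A misunderstood message wastes a reply of $k$ bits. Each message should therefore be confirmed until its error probability is about $1/k$, which takes about $(\log k)/D$ slots. With feedback and an adaptive order, this estimate is sharp.

\begin{theorem}\label{thm:long}
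For every channel with $C>0$, as $k=\log M\to\infty$,
\[
\Ca(M)=C-\left(\frac{C^2}{D}+o(1)\right)\frac{\log k}{k},
\]
where $C^2/D=0$ if $D=\infty$.
\end{theorem}

The ratio $C/D$ also arises in the second-order analysis of one-way variable-length codes \cite{YavasTan}; see also \cite{Yavas}. Here the converse must show that the confirmation slots cannot be put to use for other messages.

\subsection{Necessity}

There is nothing to prove if $D=\infty$. Otherwise, let
\[
K=\max_{x,x',y}\log\frac{Q(y|x)}{Q(y|x')}<\infty .
\]
We use the notation of Section~\ref{sec:track}. It suffices to show that every achievable rate has $w\ge(C/D-o(1))\log k$. Since $C\le D$, we may assume $w<\log k$, and hence $W\le n\log k$ for large $n$.

Fix $\delta\in(0,1/4)$ so small that $C_\delta=C-h(2\delta)-2\delta C$ is positive. Below, $o(1)$ refers to $n\to\infty$ followed by $k\to\infty$, with $\delta$ fixed.

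\subsubsection{Slots that are wasted}

Call slot $t$ \emph{stalled} at the history $y=Y^{t-1}$ if there is an internal node $v$, not owned by the speaker, such that
\[
\Pr(v\preceq P\,|\,y)\ge1-2\delta,\qquad\max_c\Pr(\xi(v)=c\,|\,v\preceq P,y)\le\delta .
\]
Such a node is unique. Two nodes of posterior probability above $1/2$ lie on one path, and every proper descendant of $v$ has posterior probability at most $\delta$.

Suppose that $v$ has length $j-1$. Given $v\preceq P$, only the speaker's messages $i>j$ contribute to the chain rule expansion of the information about $P$ in $Y_t$. For each of them, $\gamma_{i,t-1}\le\theta_{j,t-1}(P_j)\le\delta$. Conditioning first on whether $v\preceq P$ therefore gives
\[
I(P;Y_t\,|\,y)\le h(2\delta)+2\delta C+E\Big[\sum_ia_{i,t}1\{\gamma_{i,t-1}\le\delta\}\,\Big|\,y\Big].
\]
At every other history, $I(P;Y_t|y)\le C$. Let $Z$ be the number of stalled slots. Summing over $t$ and using (\ref{eq:spec}) yields $W\ge C_\delta E[Z]-\delta W/(1-\delta)$, that is,
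\begin{equation}\label{eq:stall}
W\ge(1-\delta)\,C_\delta\,E[Z].
\end{equation}

\subsubsection{Counting the stalled slots}

Put $\eta=k^{-(1-\delta)}$ and $r=\lfloor(1-2\delta)(\log k)/D\rfloor$, and take $k$ large enough that $\eta<\delta^2$ and $\delta k>1$. For $j\ge2$, let $\kappa_j\le\rho_j$ be the first times at which $\gamma_{j,t}$ exceeds $1-\delta^2$ and $1-\eta$ respectively, with the value $\infty$ if there is none. Call $j$ \emph{typical} if the following three conditions hold.
\begin{itemize}
\item[a.] $\rho_j\le N$, and $\max_c\theta_{j,t}(c)\le\delta$ for all $t\le\rho_j$.
\item[b.] $\gamma_{j,t}\ge1-\delta$ whenever $\kappa_j\le t\le N$.
\item[c.] If $\rho_j\le N$, the author of $j-1$ speaks at least $r$ times in $(\kappa_j,\rho_j]$.
\end{itemize}

For [a], equations (\ref{eq:stop}) and (\ref{eq:spec}) give $\sum_jE[d_{j,\rho_j\wedge N}]\le W/\eta$. If some value has posterior probability above $\delta$, then $d_{j,t}\ge\delta k-1$. By Doob's maximal inequality, the expected number of $j$ for which this happens by time $\rho_j\wedge N$ is at most
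\[
\frac{W}{\eta(\delta k-1)}\le n\,\frac{k^{1-\delta}\log k}{\delta k-1}=n\cdot o(1).
\]
If [a] fails in any other way, then $\max_c\theta_{j,N}(c)\le\delta$, and so $H(\theta_{j,N})\ge1$. The expected number of such $j$ is at most $\Lambda=n\cdot o(1)$.

For [b] and [c], consider $\lambda_t=\log(\gamma_{j,t}/(1-\gamma_{j,t}))$ in the filtration $(\G_{j,t})_t$. Suppose that Alice is the author of $j-1$ and that $P^{j-1}=v$. Then $\lambda_t$ is the posterior log-odds of $\A_v$. By (R), it does not change in Bob's slots. In Alice's slots it changes by $\log(Q_1(Y_t)/Q_0(Y_t))$. Here $Q_1$ and $Q_0$ are the laws of $Y_t$ given the history together with $\A_v$ or its complement, and $Y_t$ has conditional law $Q_1$. Both laws are mixtures of rows of $Q$. So the increments have magnitude at most $K$ and conditional mean at most $D$, and $2^{-\lambda_t}$ is a martingale.

This martingale is below $\delta^2/(1-\delta^2)$ at time $\kappa_j$. For [b] to fail, it must later exceed $\delta/(1-\delta)$. By the maximal inequality, this has probability at most $\delta$.

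Next, $\gamma_{j,0}\le1/2$, so $\lambda_{\kappa_j}\le2\log(1/\delta)+K$. Also $\lambda_{\rho_j}\ge(1-\delta)\log k-1$. For [c] to fail, the martingale part of $\lambda_t$ must rise by at least
\[
\delta\log k-2\log(1/\delta)-K-1
\]
within $r$ of Alice's slots after $\kappa_j$. Its variance over those slots is at most $K^2r$. By Kolmogorov's inequality, this has probability $O(1/\log k)$.

It follows that the expected number of $j\ge3$ for which both $j-1$ and $j$ are typical is at least $(1-2\delta-o(1))n$. Take such a $j$. We have
\[
\theta_{j-1,\kappa_j}(P_{j-1})\ge\gamma_{j,\kappa_j}>\delta,
\]
so [a] for $j-1$ gives $\kappa_j>\rho_{j-1}\ge\kappa_{j-1}$. By [b], at every time $t\in[\kappa_j,\rho_j]$ the node $P^{j-1}$ has posterior probability $\gamma_{j,t}\gamma_{j-1,t}\ge1-2\delta$. By [a], no value of its label has conditional probability above $\delta$. The slots counted in [c] are therefore stalled, with $v=P^{j-1}$.

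Since $v$ is unique, different $j$ supply different slots. Hence $E[Z]\ge(1-2\delta-o(1))nr$, and (\ref{eq:stall}) gives
\[
w\ge\big((1-\delta)(1-2\delta)^2C_\delta-o(1)\big)\frac{\log k}{D}.
\]
Letting $\delta\to0$ proves the upper bound in Theorem~\ref{thm:long}.

\subsection{Sufficiency}

By Theorem~\ref{thm:suf}, it is enough to give an $(M+1,T,2/k)$ code with
\begin{equation}\label{eq:T}
T=\frac kC+\Big(\frac1D+o(1)\Big)\log k .
\end{equation}
The construction follows Yavas and Tan \cite{YavasTan}, who combine the threshold code of \cite{PPV} with the confirmation step of \cite{YI}. We include the short analysis.

Draw $M+1$ infinite codewords with independent letters from a capacity-achieving input law, and let $Q^*$ be the resulting output law. The score of a codeword $x$ is the running sum of $\log(Q(Y_t|x_t)/Q^*(Y_t))$. The true score is a random walk with mean step $C$, whose steps are at most some constant $K'$. By Wald's identity, it gains $z$ in mean time at most $(z+K')/C$. For any other codeword, 2 raised to the score is a martingale with mean 1, so the score ever reaches $z$ with probability at most $2^{-z}$.

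Put $z_1=\log(M+1)+\sqrt{\log k}$ and $z_2=\log(M+1)+\log k$. The code has three stages.
\begin{enumerate}
\item Send the codeword until some score reaches $z_1$. The corresponding message is the tentative decision. It is wrong with probability at most $2^{-\sqrt{\log k}}$.
\item Take inputs $x,x'$ that attain $D$. Repeat $x$ if the tentative decision is right, and $x'$ if it is wrong. By Stein's lemma, $(1/D+o(1))\log k$ repetitions allow a test that accepts a wrong decision with probability at most $1/k$ and rejects a right one with probability $o(1)$.\footnote{If $D=\infty$, use $\lceil\sqrt{\log k}\rceil$ repetitions and accept only on seeing an output that is impossible under $x'$.} Stop if the test accepts.
\item Otherwise resume the codeword, keeping the scores, and output the first message whose score reaches $z_2$.
\end{enumerate}

The error probability is at most $1/k+M2^{-z_2}\le2/k$. Let $\nu_1$ and $\nu_2$ be the numbers of codeword letters needed for the true score to reach $z_1$ and $z_2$. Stages 1 and 3 together use at most $\nu_1+(\nu_2-\nu_1)1\{\text{reject}\}$ slots. Rejection has probability $o(1)$ and is independent of the steps of the true score after $\nu_1$. The mean length of these two stages is thus at most
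\[
\frac{z_1+K'}{C}+o(1)\cdot\frac{\log k+K'}{C}=\frac kC+o(\log k).
\]
This proves (\ref{eq:T}) and completes the proof of Theorem~\ref{thm:long}.\eop

\section{Discussion}\label{sec:disc}

A simulation is asked only for a vanishing error probability, and only at its end. At rate $C$, interaction turns this mild requirement into a zero-error requirement on each message. As in stabilization \cite{SM}, the relevant one-way problem is the one with noiseless feedback, even when the parties have none. Channels of equal capacity can therefore differ as carriers of conversation. With feedback and an adaptive order, an erasure channel loses nothing on one-bit messages, while a BSC of the same capacity does lose.

We have not computed the interactive capacity of a BSC for one-bit messages, and we do not expect the constant in Theorem~\ref{thm:gap} to be close to the truth. For the two fixed-order patterns, Theorem~\ref{thm:long} gives only an upper bound. Our results also leave open whether the bound $C/2$ of \cite{BKOS} is tight for conversations that choose their own order, and they do not cover models in which both parties may speak or listen in the same slot. The proofs use (\ref{eq:price}) only through thresholds on $\gamma_{j,t}$, so the full inequality is a natural starting point for sharper bounds.

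\end{document}
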